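# Multiscale and Local Variance Reduction for Matrix Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give two faster randomized algorithms for finding an $\epsilon$-accurate saddle point of $\min_x\max_y y^\top Ax$, where $A\in\mathbb R^{m\times n}$. The first runs in time $\widetilde O(mn+n^{3/2}/\epsilon)$ when $y$ ranges over the simplex and $x$ over the simplex or the Euclidean ball. For $m\ge n$ this improves on the bounds $\widetilde O(mn+m\sqrt n/\epsilon)$ of variance reduction and $\widetilde O(mn+m(n/\epsilon)^{2/3}+n/\epsilon^2)$ of ball acceleration. The second solves zero-sum games with at most $s$ nonzeros per row and column in time $\widetilde O(\mathsf{nnz}+s^{3/2}/\epsilon)$. More generally, it replaces the factor $\sqrt{\mathsf{nnz}}$ in the bound of Carmon, Jin, Sidford and Tian by the operator norm of the nonzero pattern of $A$.

## 1 Introduction

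We study the running time of solving

$$\min_{x\in\mathcal X}\max_{y\in\Delta^m}y^\top Ax,\qquad A\in\mathbb R^{m\times n},$$

where $\Delta^m$ is the probability simplex. In the $\ell_1$-$\ell_1$ setting (zero-sum games), $\mathcal X=\Delta^n$ and $|A_{ij}|\le1$. In the $\ell_2$-$\ell_1$ setting (hard-margin support vector machines), $\mathcal X$ is the unit ball $\mathbb B^n$ and the rows of $A$ have Euclidean norm at most $1$.

Let $\mathsf{nnz}$ be $m+n$ plus the number of nonzeros of $A$, and let $\mathsf{rcs}$ be the largest number of nonzeros in a row or column. The main theorem of Carmon, Jin, Sidford and Tian [CJST20] solves $\ell_1$-$\ell_1$ games in time

$$\widetilde O\big(\mathsf{nnz}+\sqrt{\mathsf{nnz}}\cdot L_{\mathsf{co}}/\epsilon\big),\tag{1}$$

where $L_{\mathsf{co}}$ is the largest Euclidean norm of a row or column. For a dense sign matrix with $m\ge n$, the coefficient of $1/\epsilon$ is $m\sqrt n$. For a square sign matrix with $\mathsf{rcs}=O(1)$, it is $\sqrt n$. We reduce these coefficients to $n^{3/2}$ and $1$.

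### 1.1 Our results

| Method | Runtime | Dense, $\epsilon=m^{-1/2}$ | $m=n$, $\mathsf{rcs}=O(1)$, $\epsilon<1/n$ |
|---|---|---|---|
| Sampling [GK95, CHW12, CJST20] | $\mathsf{nnz}+\mathsf{rcs}/\epsilon^2$ | $m^2$ | $1/\epsilon^2$ |
| Coordinate variance reduction [CJST20] | $\mathsf{nnz}+\sqrt{\mathsf{nnz}}\,L_{\mathsf{co}}/\epsilon$ | $m^{3/2}n^{1/2}$ | $\sqrt n/\epsilon$ |
| Ball acceleration [CJJS24, CJOS24] | $mn+m(n/\epsilon)^{2/3}+n/\epsilon^2$ | $m^{4/3}n^{2/3}$ | $n/\epsilon^2$ |
| Interior point [BLL+21] | $mn+n^{5/2}$ | $mn+n^{5/2}$ | $n^{5/2}$ |
| **Theorem 1** | $mn+n^{3/2}/\epsilon$ | $\boldsymbol{mn}$ | $n^{3/2}/\epsilon$ |
| **Theorem 2** | $\mathsf{nnz}+\Gamma(A)/\epsilon$ | $m^{3/2}n^{1/2}$ | $\boldsymbol{1/\epsilon}$ |

*Table 1. Runtimes for $\ell_1$-$\ell_1$ games with $m\ge n$, omitting logarithmic factors.*

**Rectangular games.** Theorem 1 finds a primal-dual pair in time $\widetilde O(mn+n^{3/2}/\epsilon)$ in both settings. For zero-sum games, symmetry then gives $\widetilde O(mn+\min\{m,n\}^{3/2}/\epsilon)$.

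On dense inputs this is nearly linear whenever $\epsilon\ge\sqrt n/m$. Since $n^{3/2}/\epsilon\le n^2+n/\epsilon^2$, it removes the middle term of the ball acceleration bound. It meets the interior point bound at $\epsilon=1/n$.

**Sparse games.** Let $P_t$ be the $0/1$ matrix marking the entries with $|A_{ij}|\ge t$, and let $P$ mark all nonzero entries. Theorem 2 solves $\ell_1$-$\ell_1$ games in time $\widetilde O(\mathsf{nnz}+\Gamma(A)/\epsilon)$, where

$$\Gamma(A):=\sup_{t>0}\ t\,\|P_t\|_{\rm op}\sqrt{\mathsf{rcs}(P_t)}.$$

Since $t\sqrt{\mathsf{rcs}(P_t)}\le L_{\mathsf{co}}$ and $\|P_t\|_{\rm op}\le\min\{\|P\|_{\rm op},\mathsf{rcs}(P_t)\}$, we have

$$\Gamma(A)\le\|P\|_{\rm op}L_{\mathsf{co}}\le\sqrt{\mathsf{nnz}}\,L_{\mathsf{co}}\qquad\text{and}\qquad\Gamma(A)\le\max_a\|a\|_{2/3}\le\mathsf{rcs}^{3/2},$$

where $a$ ranges over the rows and columns. The first chain shows that Theorem 2 is never worse than (1), up to logarithmic factors. The second bounds the coefficient of $1/\epsilon$ by numerical sparsity alone.

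**Limits of the results.** Lowering the exponent $3/2$ in the $\ell_2$-$\ell_1$ bound would give faster solvers for general dense linear systems (Section 6). This is evidence of tightness and not a lower bound.

A natural common strengthening of our theorems is $\widetilde O(\mathsf{nnz}+s^{3/2}/\epsilon)$ for zero-sum games in which only the *rows* are $s$-sparse. We obtain this when $A$ is dense or its columns are also $s$-sparse. We do not prove it in general.

### 1.2 Our approach

**Multiscale variance reduction.** In the first method, the dual weight of a row is a function of its cumulative payoff, so any one weight can be computed in $O(n)$ time. A sketch finds the rows whose weights have moved, at cost $\widetilde O(n)$ each.

To bound the total movement, we add an optimistic correction for every dyadic time interval. Each correction earns the dual player roughly the squared movement over its interval, and the primal regret bounds the total earnings.

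We estimate gradients by summing sampled differences along the binary expansion of the iteration number. A sample that is used for $\tau$ steps would ordinarily need about $\tau^2$ rows. For $\tau\ge\sqrt n$, we show that about $n$ rows drawn by leverage scores suffice, together with rows drawn according to their movement. The sampling error then acts as a small perturbation of every dual weight, which the corrections absorb.

**Local variance reduction.** The method of [CJST20] refreshes its whole reference point at once. Our second method refreshes each coordinate at a rate proportional to its weight. The weights sum to $\widetilde O(1)$, so the dimension drops out of the cost.

### 1.3 Related work

**Matrix games.** The closest results are [CJST19, CJST20] and the primal method of [CJJS24], for which [CJOS24] recovers a dual solution.

The number of matrix-vector products needed is now known to be $\widetilde\Theta(\epsilon^{-2/3})$ [KOS26a, KS25, WF26]; see [KOS26b] for fast query-efficient classification. On a dense matrix with $m\ge n$, that many products cost more than Theorem 1 for all $\epsilon\ge1/n$.

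Interior point methods based on fast matrix multiplication [CLS19] benefit from the recently announced bound $\omega\le9/4$ [OAI26] and remain preferable at high accuracy. Their bounds are at least $m^2$. Thus for $\epsilon=m^{-1/2}$ and $m=n^a$ with $1<a<3/2$, Theorem 1 is polynomially faster than all of these methods, whatever the value of $\omega$.

**Techniques.** We use the following ideas from earlier work.

- Controlling movement at all dyadic scales is central to the prox multi-point method of [KOS26a]. We obtain such control through a form of optimism [RS13].
- Dyadic lazy updates, and sketch-based sampling combined with leverage scores, come from interior point methods [BLSS20, BLL+21]. Hiding the sketch by rejection sampling also appears in [CJJS24].
- Tree-structured gradient estimators appear in [AFKT21]. Estimating leverage scores by repeatedly halving a ridge term follows [KLM+14].
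- The sparse method builds on the local norms, sampling from the sum, and Taylor expansions of [CJST20], the loopless analysis of [AM22], and the weight-dependent sampling of [ST18].

### 1.4 Paper organization

Section 2 fixes notation and data structure interfaces. Section 3 analyzes the multiscale method, and Section 4 proves the two theorems. Section 5 implements the data structures, and Section 6 gives applications.

## 2 Preliminaries

### 2.1 The problem and optimality criterion

Write $a_i$ for the $i$th row of $A$. Let $\|\cdot\|$ be the $\ell_1$ norm when $x$ lies in the simplex and the $\ell_2$ norm when it lies in the ball, so that $\|a_i\|_*\le1$. We allow a linear term with $\|c\|_\infty\le1$ and define

$$f(x,y):=y^\top(Ax+c),\qquad \mathrm{Gap}(x,y):=\max_{y'}f(x,y')-\min_{x'}f(x',y).$$

We assume $m,n\ge2$ and $\epsilon\in(0,1)$. The notation $\widetilde O$ hides powers of $\log(mn/\epsilon)$. Real arithmetic, elementary functions and draws of standard random variables have unit cost.

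The gap can be evaluated in time $O(\mathsf{nnz})$. By restarting, an algorithm that succeeds with constant probability within a time bound therefore gives an always-correct algorithm with the same expected time.

### 2.2 Standard tools

**Fact 1** (Freedman's inequality [Tro11]). *Let $Z_j\in\mathbb R^k$ be a finite martingale difference sequence with $\|Z_j\|_2\le b$ and $\sum_j\mathbb E[\|Z_j\|_2^2\mid\text{past}]\le b^2$. For $\Lambda\ge6$, we have $\Pr[\|\sum_jZ_j\|_2>\Lambda b]\le(k+1)e^{-\Lambda}$.*

**Fact 2** (matrix Chernoff [Tro12]). *Let $H=\sum_ib_ib_i^\top+\lambda I\in\mathbb R^{n\times n}$ with $\lambda>0$. Keep each $i$ independently with probability $p_i\ge\min\{1,10\Lambda\, b_i^\top H^{-1}b_i\}$. With probability at least $1-2ne^{-\Lambda}$, the matrix $\sum_{\rm kept}b_ib_i^\top/p_i+\lambda I$ lies between $H/2$ and $2H$.*

**Fact 3** (accelerated regression [FGKS15, All17]). *Let $Q\in\mathbb R^{N\times n}$ and $H=Q^\top Q+\lambda I$. A linear system in $H$ can be solved to relative error $\delta$ in the $H$-norm, with probability $1-\delta$, in time $\widetilde O\big(n(N+\sqrt{N\|Q\|_F^2/\lambda})\log(1/\delta)\big)$.*

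### 2.3 Data structure interfaces

**RowSampler** stores weights $\bar d\in\mathbb R^m_{>0}$. Initialization takes time $\widetilde O(mn)$, and changing one weight takes time $\widetilde O(n)$.

Given a matrix $U$ with $n$ rows and $\widetilde O(1)$ columns, $\mathtt{Sample}(U)$ returns each $i$ independently with probability $\min\{1,q_i\}$, where $q_i=\bar d_i\|U^\top a_i\|_2^2$. Its expected time is $\widetilde O(n+n\sum_i\min\{1,q_i\})$. Over polynomially many adaptive operations, the implementation can be coupled to agree with this ideal behavior with probability $0.99$.

**DriftMaintainer** stores $\vartheta,G\in\mathbb R^{n+m}$ and has parameters $h,\mu,\delta>0$. Let $z\in\Delta^n\times\Delta^m$ be $\exp(\vartheta)$ normalized on each simplex. The structure supports:

- reading or changing one entry of $\vartheta$ or $G$;
- the operation $\mathtt{Drift}$, which sets $\vartheta\gets(\vartheta-hG)/(1+h\mu)$;
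- reading an entry of, or sampling an index from, a vector $\tilde z\in\Delta^n\times\Delta^m$ with $|\tilde z_i-z_i|\le\delta z_i$.

For inverse-polynomial $\delta$, the total time is nearly linear in the sum of $m+n$, the number of operations, and the total $\ell_1$ distance that $\vartheta$ moves in calls to $\mathtt{Drift}$.

## 3 Framework

This section solves a feasibility problem:

$$\text{find }x\in\mathcal X\text{ with }\max_ia_i^\top x\le\epsilon,\quad\text{or}\quad y\in\Delta^m\text{ with }\min_{u\in\mathcal X}y^\top Au>0.\tag{2}$$

There are two setups.

- In the simplex setup, $\mathcal X=\Delta^n$, $V_x(u)=\sum_ju_j\log(u_j/x_j)$, $R=\sqrt n$, and $x_{-1}$ is uniform.
- In the Euclidean setup, $\mathcal X\subseteq\mathbb B^n$ is closed and convex, with $O(n)$-time projection and linear minimization. Here $V_x(u)=\frac12\|x-u\|_2^2$, $R=1$, and $x_{-1}\in\mathcal X$ is arbitrary.

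In both, $\|a_i\|_2\le R$, the divergence $V_x(u)\ge\frac12\|x-u\|^2$ is convex in $x$, and $V_{x_{-1}}(u)\le\Theta:=2+\log n$.

Let $\Lambda=C_0\log(mn/\epsilon)$ for a large constant $C_0$, and let $T$ be the least power of two with $T\ge\Lambda^2/\epsilon$. Set

$$\eta=\frac1\Lambda,\quad\gamma=\frac1{20\Lambda},\quad\alpha=\frac1{2\sqrt n},\quad\theta=\frac{\Lambda^{-8}}{m+\sqrt n\,T},\quad\nu=\Lambda^2\sqrt\theta.$$

A *dyadic interval* is a set of times $[j2^l,(j+1)2^l)\subseteq[0,T)$. There are at most $\Lambda$ possible lengths. For $t\ge1$, let $\tau_t$ be the largest power of two dividing $t$, and let $I_t=[t,t+\tau_t)$.

### 3.1 The multiscale method

**Dual weights.** Let $\phi(s)=e^s-1$ for $s\ge0$ and $\phi(s)=-\log(1-s)$ for $s\le0$. Given primal iterates $x_0,x_1,\ldots$, define

$$X_t=\eta\sum_{t'<t}x_{t'},\quad s_t=AX_t,\quad y_{t,i}=\frac{\phi'(s_{t,i})}m,\quad d_{t,i}=\frac{\phi''(s_{t,i})}m,\quad F_t=\frac1m\sum_i\phi(s_{t,i}).$$

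The algorithm stores lazy values $\bar d_i$. To *reset* row $i$ at time $t$ is to set $\bar d_i\gets d_{t,i}$. Let $\mathrm{age}_i(t)$ be the time since the last reset of row $i$, measured after the resets at time $t$. Row $i$ is *old* for a dyadic interval $I$ starting at $b$ if $\mathrm{age}_i(b)\ge|I|$.

**Optimistic weights.** For a dyadic interval $I$ starting at $b$, let

$$\chi_{I,i}(y)=\begin{cases}y-y_{b,i}&\text{if $i$ is old for $I$,}\\ \max\{y-y_{b,i},\,-y\}&\text{otherwise.}\end{cases}$$

Ideally, the primal player would receive the gradient $A^\top h_t$, where

$$h_{t,i}=y_{t,i}+\gamma\sum_{I\ni t}\chi_{I,i}(y_{t,i})+4\cdot\mathbf 1[t\text{ odd}]\,(y_{t,i}-y_{t-1,i}).\tag{3}$$

**Gradient estimator.** Call $t$ *fine* if $\tau_t<\sqrt n$ and *coarse* otherwise. For fine $t$, put $\sigma_{t,i}=\bar d_i$. For coarse $t$, let $O_t$ be the set of rows that are old for $I_t$, and put

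$$\lambda_t=\frac{R^2}{\tau_t^2},\qquad H_t=\sum_{i\in O_t}\bar d_ia_ia_i^\top+\lambda_tI,\qquad\sigma_{t,i}=\mathbf 1[i\in O_t]\,\bar d_i\,a_i^\top H_t^{-1}a_i.$$

These leverage scores are at most $1$ and sum to at most $n$.

At time $t\ge1$ we include each row in a set $S_t$ independently, with any probabilities satisfying

$$p_{t,i}\ge\min\Big\{1,\ \max\Big\{\frac{\bar d_i(s_{t,i}-s_{t-\tau_t,i})^2}\theta,\ \frac{\tau_t}{\mathrm{age}_i(t)},\ \sigma_{t,i}\Big\}\Big\}.\tag{4}$$

Starting from $\hat h_0=h_0=y_0$, define

$$\hat h_{t,i}=\hat h_{t-\tau_t,i}+\mathbf 1[i\in S_t]\,\frac{h_{t,i}-h_{t-\tau_t,i}}{p_{t,i}},\qquad g_t=A^\top\hat h_t,\qquad Y_k=\sum_{t<k}\hat h_t.$$

**Algorithm 1.** Reset every row at time $0$, compute $g_0$, and set $\hat x_{-1}=x_{-1}$. For $t=0,\ldots,T-1$:

1. If $t\ge1$, find all rows with $\bar d_i(s_{t,i}-s_{b,i})^2\ge\theta$ for some dyadic interval $[b,t)$. Then reset them.
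2. If $t\ge1$, draw $S_t$ and compute $g_t$ from $g_{t-\tau_t}$.
3. Set $x_t=\arg\min_{x\in\mathcal X}\{\eta\langle g_t,x\rangle+(1-\alpha)V_{x_{t-1}}(x)+\alpha V_{\hat x_{t-1}}(x)\}$ and $\hat x_t=(1-\alpha)\hat x_{t-1}+\alpha x_t$.
4. If $\min_{u\in\mathcal X}\langle g_0+\dots+g_t,u\rangle>0$, return $Y_{t+1}/\|Y_{t+1}\|_1$.

If the loop finishes, return $X_T/(\eta T)$.

**Proposition 1.** *With probability at least $0.99$, the following hold for as long as (4) is satisfied. Every iteration $t$ that starts has $\|y_t\|_1\le\Lambda$, and the output solves (2). Moreover, summing over the dyadic intervals that end at these iterations,*

$$\sum_{[b,t)}\sum_i\min\Big\{1,\frac{\bar d_i(s_{t,i}-s_{b,i})^2}\theta\Big\}=\widetilde O(1/\theta),\tag{5}$$

*where $\bar d$ may be taken before or after Step 1 of iteration $t$.*

### 3.2 Convergence analysis

The function $\phi''$ is increasing, $\log\phi''$ is $2$-Lipschitz, and $\phi'=\max\{\phi'',\sqrt{\phi''}\}$. In particular, $d_{t,i}\le\min\{y_{t,i},my_{t,i}^2\}$. Also, $(\phi'')^{-1/2}$ is $1$-Lipschitz. So with $\rho=|w|\sqrt{\phi''(s)}$,

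$$(1+\rho)^{-2}\le\frac{\phi''(s+w)}{\phi''(s)}\le(1-\rho)^{-2},\tag{6}$$

where the upper bound requires $\rho<1$. Each $s_{t,i}$ moves by at most $\eta$ per iteration.

**Lemma 1.** *After Step 1, $d_{t,i}$ and $y_{t,i}$ are within a factor $2$ of their values $\bar d_i$ and $\bar y_i$ at the last reset. Before Step 1, $d_{t,i}$ is within a factor $4$ of $\bar d_i$.*

*Proof.* We use induction on $t$. The second claim follows from the first at time $t-1$, since $e^{2\eta}\le2$.

Suppose row $i$ was last reset at $t_0<t$. Split $[t_0,t)$ into at most $2\Lambda$ dyadic intervals. None of them triggered a reset, so (6) applies at the right endpoint of each with $\rho\le2\sqrt{m\theta}$. Hence $\log d_{\cdot,i}$ changes by at most $2\Lambda\cdot8\sqrt{m\theta}\le\log2$. The claim for $y$ follows from $\phi'=\max\{\phi'',\sqrt{\phi''}\}$. ∎

For a horizon $k$ and a dyadic interval $I$ starting at $b<k$, define

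$$w_{I,i}=s_{\min\{b+|I|,k\},i}-s_{b,i},\qquad E_{I,i}(k)=\int_{s_{b,i}}^{s_{b,i}+w_{I,i}}\chi_{I,i}\big(\phi'(s)/m\big)\,ds.$$

Let $E(k)=\sum_{I,i}E_{I,i}(k)$. This measures the earnings of the optimistic corrections.

**Lemma 2.** *Let $\rho=|w_{I,i}|\sqrt{md_{b,i}}$. Then $E_{I,i}(k)\ge\min\{\rho,1/4\}^2/(4m)$. If $i$ is old for $I$, then also $E_{I,i}(k)\ge\min\{\rho,\rho^2\}/(4m)$.*

*Proof.* For an old row, integrating (6) twice gives $mE_{I,i}\ge\rho-\log(1+\rho)\ge\frac14\min\{\rho,\rho^2\}$.

For any row the integrand has the sign of $s-s_{b,i}$, so shortening the range of integration can only decrease $E_{I,i}$. We may therefore assume $\rho\le1/4$. Then (6) gives $\phi'(s)/m\ge y_{b,i}/2$ on the range. The two definitions of $\chi_{I,i}$ agree there, and the same calculation applies. ∎

**Lemma 3.** *Suppose $\|y_t\|_1\le\Lambda$ for all $t<k$, and let $N_k=\sum_{t<k}y_t$. Then $\sum_{t<k}h_t\ge N_k/2$ entrywise, and*

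$$\sum_{t<k}\langle h_t,s_{t+1}-s_t\rangle\ge F_k+\gamma E(k)-\frac14\sum_{t<k}\|x_t-x_{t-1}\|^2-1.$$

*Proof.* If $i$ is not old for $I$, then $\chi_{I,i}(y_{t,i})\ge-y_{t,i}$. If it is old, then $\chi_{I,i}\ge-y_{b,i}$, and Lemma 1 gives $|I|y_{b,i}\le4\sum_{t\in[b-|I|,b)}y_{t,i}$. So the intervals of any one length contribute at least $-5\gamma N_{k,i}$ to $\sum_th_{t,i}$. The last term of (3) is at least $-8\eta y_{t,i}$. Since $5\gamma\Lambda+8\eta\le1/2$, the first claim follows.

For the second claim, write the first two terms of (3) as $\Psi_{t,i}(y_{t,i})$. The function $\Psi_{t,i}$ is $2$-Lipschitz, and

$$\sum_{t<k}\sum_i\int_{s_{t,i}}^{s_{t+1,i}}\Psi_{t,i}\big(\phi'(s)/m\big)\,ds=F_k+\gamma E(k).$$

Replacing an integrand by its initial value costs at most $(s_{t+1,i}-s_{t,i})^2$ times the maximum of $\phi''/m$ on the segment.

Pair each odd $t$ with $t-1$. Put $w=s_{t,i}-s_{t-1,i}$ and $w'=s_{t+1,i}-s_{t,i}$. By the mean value theorem $y_{t,i}-y_{t-1,i}=\tilde d_iw$, where $\tilde d_i\le2y_{t,i}$ and $\phi''/m\le2\tilde d_i$ on both segments. The last term of (3) and the two replacement errors together contribute at least

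$$4\tilde d_iww'-2\tilde d_i(w^2+w'^2)=-2\tilde d_i(w'-w)^2\ge-2\tilde d_i\eta^2\|x_t-x_{t-1}\|^2.$$

Sum over $i$ and use $4\Lambda\eta^2\le1/4$. A final unpaired step costs at most $2\Lambda\eta^2\le1$. ∎

We turn to the sampling error. For the analysis, halt the algorithm before it draws $S_t$ if $\|y_t\|_1>\Lambda$ or if (4) fails. Let $K$ be the number of completed iterations. Define

$$\xi_t=(\hat h_t-\hat h_{t-\tau_t})-(h_t-h_{t-\tau_t})\quad\text{for }1\le t<K,$$

and set $\xi_t=0$ for $t\ge K$. Then $\hat h_{t'}=h_{t'}+\sum_{t:\,I_t\ni t'}\xi_t$ for $t'<K$.

**Lemma 4.** *Conditioned on everything preceding the draw of $S_t$, the $\xi_{t,i}$ are independent with mean zero. They vanish unless $\mathrm{age}_i(t)>\tau_t$, and*

$$\mathbb E\,\xi_{t,i}^2\le144\,\theta\bar d_i,\qquad|\xi_{t,i}|\le12\sqrt{\theta\bar d_i/p_{t,i}}.$$

*Proof.* Only rows with $p_{t,i}<1$ matter, and these have $\mathrm{age}_i(t)>\tau_t$.

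A dyadic interval of length at most $\tau_t$ that contains $t$ starts at $t$, so it contributes zero to $h_t$. The same holds for $t-\tau_t$. A longer dyadic interval contains both times or neither. Finally, $t-\tau_t$ is even, and it equals $t-1$ if $t$ is odd. Using Lemma 1 and (4), we obtain

$$|h_{t,i}-h_{t-\tau_t,i}|\le6|y_{t,i}-y_{t-\tau_t,i}|\le12\bar d_i|s_{t,i}-s_{t-\tau_t,i}|\le12\sqrt{\theta\bar d_ip_{t,i}}.$$

Both bounds follow. ∎

**Lemma 5.** *Write $t^+=\min\{t+\tau_t,k\}$ and $r_t=\|x_t-\hat x_{t-1}\|$. With probability at least $0.99$, for all $1\le k\le K$ we have $Y_k>0$ and*

$$\Big|\sum_{1\le t<k}\langle A^\top\xi_t,X_{t^+}-X_t\rangle\Big|\le\frac\gamma2E(k)+\frac\alpha2\sum_{t<k}r_t^2+3.\tag{7}$$

*Proof.* We apply Fact 1 at most $\mathrm{poly}(m,n,T)$ times, treating each fixed $k\le T$ separately, and take a union bound.

*Positivity.* We have $Y_{k,i}=\sum_{t<k}h_{t,i}+\sum_{1\le t<k}(t^+-t)\xi_{t,i}$. By Lemmas 1 and 4 and $\bar d_i\le m\bar y_i^2$, term $t$ of the second sum has conditional standard deviation at most

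$$24\sqrt{\theta m}\sum_{t'\in[t-\tau_t,t)}y_{t',i}.$$

When this term is nonzero, $p_{t,i}\ge\tau_t/\mathrm{age}_i(t)$. Its magnitude is therefore at most $12\sqrt{\theta m}\,\bar y_i\,\mathrm{age}_i(t)\le24\sqrt{\theta m}\,N_{t,i}$.

Fix a power of two $N\in[1/m,2\Lambda T]$, and keep only the terms with $N_{t,i}\le N$. This condition is predictable, and the standard deviations of the kept terms sum to at most $24\Lambda\sqrt{\theta m}\,N$. By Fact 1 their sum has magnitude at most $24\Lambda^2\sqrt{\theta m}\,N\le N/8$. Taking $N\in[N_{k,i},2N_{k,i})$ and using Lemma 3 gives $Y_{k,i}\ge N_{k,i}/4>0$.

*Splitting the error.* We write $A^\top\xi_t=A^\top\xi'_t+e_t$ as follows.

For fine $t$, take $\xi'_t=0$. Here $|\xi_{t,i}|\le12\sqrt\theta$ because $p_{t,i}\ge\min\{1,\bar d_i\}$. Also $\sum_i\mathbb E\,\xi_{t,i}^2\le288\Lambda\theta$.

For coarse $t$, take

$$\xi'_{t,i}=\mathbf 1[i\in O_t]\,\bar d_i\,a_i^\top H_t^{-1}A^\top\xi_t,\qquad e_t=\lambda_tH_t^{-1}A^\top\xi_t.$$

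For a fixed vector $v$ and $i\in O_t$, Cauchy–Schwarz gives $\bar d_i(a_i^\top v)^2\le\sigma_{t,i}\|v\|_{H_t}^2$. Hence each term of $\sum_i\xi_{t,i}a_i^\top v$, and the standard deviation of this sum, is at most $12\sqrt\theta\|v\|_{H_t}$. We use this for two choices of $v$:

- $v=\bar d_iH_t^{-1}a_i$ with $i\in O_t$, which has $\|v\|_{H_t}=\sqrt{\bar d_i\sigma_{t,i}}$;
- $v=\lambda_tH_t^{-1}x$ with $\|x\|_2\le1$, which has $\|v\|_{H_t}\le R/\tau_t$.

Apply Fact 1 to each coordinate, or to the whole vector $e_t$ when $t$ is fine and the setup is Euclidean. With $\beta_t=\min\{1,\sqrt n/\tau_t\}$, we get

$$|\xi'_{t,i}|\le\nu\sqrt{\bar d_i\sigma_{t,i}},\qquad\|e_t\|_*\le\nu\beta_t.\tag{8}$$

Moreover, $\langle e_t,\hat x_{t-1}\rangle$ is a sum of conditionally independent mean-zero terms. Each term, and the standard deviation of the sum, is at most $17\sqrt{\Lambda\theta}\,\beta_t$.

*The contribution of $\xi'$.* Let $t$ be coarse and $i\in O_t$. Let $\rho$ be as in Lemma 2 for $I=I_t$, and put $\kappa=\nu\sqrt{2m\sigma_{t,i}}\le\gamma/8$. Then

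$$|\xi'_{t,i}w_{I_t,i}|\le\frac{\kappa\rho}m\le\frac1m\Big(\frac\gamma8\min\{\rho,\rho^2\}+\frac{2\kappa^2}\gamma\Big)\le\frac\gamma2E_{I_t,i}(k)+\frac{4\nu^2\sigma_{t,i}}\gamma.$$

There are at most $T/\sqrt n$ coarse times. The total is thus at most $\frac\gamma2E(k)+4\nu^2\sqrt n\,T/\gamma\le\frac\gamma2E(k)+1$.

*The contribution of $e$.* For $t'\in[t,t^+)$, the recursion for $\hat x$ gives $\|x_{t'}-\hat x_{t-1}\|\le r_{t'}+\alpha\sum_{j\in[t,t^+)}r_j$. By (8),

$$\big|\langle e_t,\,X_{t^+}-X_t-\eta(t^+-t)\hat x_{t-1}\rangle\big|\le\nu\beta_t(1+\alpha\tau_t)\sum_{j\in[t,t^+)}r_j\le2\nu\sum_{j\in[t,t^+)}r_j.$$

Summed over $t$, this is at most

$$2\nu\Lambda\sum_{j<k}r_j\le\frac\alpha2\sum_{j<k}r_j^2+\frac{2\nu^2\Lambda^2T}\alpha\le\frac\alpha2\sum_{j<k}r_j^2+1.$$

What remains is the martingale $\sum_t\eta(t^+-t)\langle e_t,\hat x_{t-1}\rangle$. Since $\sum_t\tau_t^2\beta_t^2\le\sqrt n\sum_t\tau_t\le\Lambda\sqrt n\,T$, Fact 1 bounds it by $17\Lambda^2(\theta\sqrt n\,T)^{1/2}\le1$. ∎

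*Proof of Proposition 1.* The optimality condition of Step 3 and the three-point identity give, for all $u\in\mathcal X$,

$$\eta\langle g_t,x_t-u\rangle\le(1-\alpha)\big[V_{x_{t-1}}(u)-V_{x_t}(u)\big]+\alpha\big[V_{\hat x_{t-1}}(u)-V_{x_t}(u)\big]-\tfrac14\|x_t-x_{t-1}\|^2-\tfrac\alpha2r_t^2.$$

By convexity, the second term on the right is at most $V_{\hat x_{t-1}}(u)-V_{\hat x_t}(u)$. The divergences therefore telescope to at most $2\Theta$.

On the other hand, $\eta\sum_{t<k}\langle g_t,x_t\rangle$ equals $\sum_{t<k}\langle h_t,s_{t+1}-s_t\rangle$ plus the sum in (7). Lemmas 3 and 5 now yield

$$F_k+\tfrac\gamma2E(k)\le2\Theta+4+\eta\langle A^\top Y_k,u\rangle\qquad\text{for all }k\le K,\ u\in\mathcal X.$$

If iteration $k-1$ returns, its output solves (2) because $Y_k>0$. Otherwise some $u$ makes the last term nonpositive. Since $\phi(s)\ge\phi'(s)-1-\log(1+T)$ for $|s|\le T$, we then have

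$$\|y_k\|_1+\tfrac\gamma2E(k)\le2\Theta+5+\log(1+T)\le\Lambda.$$

So the halt for $\|y_k\|_1>\Lambda$ never occurs, and $E(k)\le40\Lambda^2$. At $k=T$ we get $s_{T,i}\le\log(m\Lambda)\le\eta T\epsilon$, so $X_T/(\eta T)$ solves (2).

Finally, consider a term of (5), with $\rho$ as in Lemma 2. If $\rho>1/4$, then $E_{I,i}\ge1/(64m)\ge\theta/64$. Otherwise $\bar d_i\le4d_{t,i}\le8d_{b,i}$ by Lemma 1 and (6), so $\bar d_iw_{I,i}^2\le32E_{I,i}$. In both cases the term is at most $64E_{I,i}/\theta$, which proves (5). ∎

## 4 Matrix games

### 4.1 Rectangular games

#### 4.1.1 Implementation details

We run Algorithm 1 with a RowSampler holding $\bar d$. We store all $X_t$ and $g_t$, and the reset times of each row. Any single $h_{t,i}$ can then be evaluated in time $\widetilde O(n)$. The vector $Y_k$ is formed only on return, from the stored sparse differences $\hat h_t-\hat h_{t-\tau_t}$.

**Resets.** For each dyadic interval $[b,t)$, the call $\mathtt{Sample}((X_t-X_b)/\sqrt\theta)$ returns every row that this interval requires us to reset. We test the returned rows exactly. By (5), the expected output sizes sum to $\widetilde O(1/\theta)$, and there are $\widetilde O(1/\theta)$ resets.

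**Sampling.** We take $S_t$ to be the union of three independent samples, one for each term in (4). For a sampled row, the three inclusion probabilities, and hence $p_{t,i}$, can be computed in time $\widetilde O(n)$.

The first sample is a call to RowSampler, and (5) again bounds its total size.

For the second, we keep the rows sorted by age in a balanced tree. They split into $O(\Lambda)$ ranges on which $\min\{1,\tau_t/\mathrm{age}_i(t)\}$ varies by at most a factor $2$. We sample each range by geometric skips and rejection.

Each reset, including those at time $0$, contributes a harmonic sum of size $O(\Lambda)$ for each value of $\tau_t$. Hence

$$\sum_{t,i}\min\{1,\tau_t/\mathrm{age}_i(t)\}=\widetilde O(1/\theta).\tag{9}$$

At a fine time, the third sample has expected size at most $2\Lambda$. We draw it from a second RowSampler whose rows all equal the scalar $1$.

**Leverage scores.** At a coarse time $t$, let $H(\lambda)=\sum_{i\in O_t}\bar d_ia_ia_i^\top+\lambda I$. Suppose that for some $\lambda\ge\lambda_t$ we have a matrix $Q$ with $\widetilde O(n)$ rows such that $\tilde H=Q^\top Q+\lambda I$ lies between $H(\lambda)/2$ and $2H(\lambda)$. Then

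$$\|Q\|_F^2/\lambda\le2\operatorname{tr}H(\lambda)/\lambda\le4\Lambda\tau_t^2+2n=\widetilde O(\tau_t^2).$$

By Fact 3, a linear system in $\tilde H$ takes time $\widetilde O(n^{3/2}\tau_t)$.

For independent standard Gaussian vectors $\zeta,\zeta'$, the vector $\tilde H^{-1}(Q^\top\zeta+\sqrt\lambda\zeta')$ has covariance $\tilde H^{-1}$. Compute $\Theta(\Lambda)$ independent copies, each to $\tilde H$-norm error $1/10$. By Gaussian concentration, a fixed scaling of these columns gives a matrix $U$ that with high probability satisfies

$$a_i^\top H(\lambda)^{-1}a_i\le\|U^\top a_i\|_2^2\le O(1)\cdot a_i^\top H(\lambda)^{-1}a_i\qquad\text{for all }i.$$

Call $\mathtt{Sample}(\sqrt{20\Lambda}\,U)$ and discard the rows outside $O_t$. Since $H(\lambda/2)\succeq H(\lambda)/2$, Fact 2 shows that the rescaled sample is, with high probability, a valid $Q$ for $\lambda/2$.

We start from the least $\lambda=2^j\lambda_t\ge2\Lambda R^2$, where the empty $Q$ is valid, and halve $O(\Lambda)$ times. At $\lambda=\lambda_t$, the call $\mathtt{Sample}(U)$ gives the third sample. Each call returns $\widetilde O(n)+(m-|O_t|)$ rows in expectation, and (9) bounds the sum of the terms $m-|O_t|$.

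#### 4.1.2 Algorithm guarantee

**Theorem 1.** *In the $\ell_1$-$\ell_1$ and $\ell_2$-$\ell_1$ settings, a pair with $\mathrm{Gap}(x,y)\le\epsilon$ can be computed in expected time*

$$\widetilde O\big(mn+n^{3/2}/\epsilon\big).$$

*Proof.* Consider the event that Proposition 1 holds and all leverage score computations succeed. On it, the conditional expected sample sizes sum to $\widetilde O(1/\theta+T+n\cdot T/\sqrt n)=\widetilde O(m+\sqrt n\,T)$. Each sampled row and each iteration costs $\widetilde O(n)$. The linear systems cost $\widetilde O(n^{3/2}\sum_t\tau_t)=\widetilde O(n^{3/2}T)$.

Apply Markov's inequality to the run stopped just before these bounds are exceeded. It follows that Algorithm 1 solves (2) in time $\widetilde O(mn+n^{3/2}/\epsilon)$ with probability at least $0.9$. We check its output and restart if needed.

Given $v\in[-2,2]$, apply this with accuracy $\epsilon/12$ to the following instance.

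- For the simplex, use the rows $(a_i+(c_i-v)\mathbf 1)/4$.
- For the ball, use the rows $(a_i,c_i-v)/4$ and the domain $\{(x,1)/\sqrt2:x\in\mathbb B^n\}$.

We obtain either $x$ with $\max_yf(x,y)\le v+\epsilon/2$ or $y$ with $\min_xf(x,y)>v$. Any $x$ certifies the upper bound $2$, and any $y$ certifies the lower bound $-2$. Bisect on $v$ until the interval has length at most $\epsilon/2$, and return the certificates of its two endpoints. ∎

### 4.2 Sparse games

We now treat $\ell_1$-$\ell_1$ games with $c=0$, using notation independent of Section 3. By scaling, assume $\max_{ij}|A_{ij}|=1$. Delete all entries of magnitude below $\epsilon$, which changes the gap by at most $2\epsilon$.

#### 4.2.1 Gradient estimator

**Lemma 6.** *In time $\widetilde O(\mathsf{nnz})$ we can partition the entries into $B=\widetilde O(1)$ blocks with the following property. Each block has a threshold $t$, and its entries have magnitude in $[t,2t)$. If the row and column of an entry contain $d$ and $d'$ entries of its block, then $\sqrt{dd'}\le2\|P_t\|_{\rm op}$.*

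*Proof.* Group the entries by magnitude. Let $S$ be a subset of one group, with row degrees $d_i$ and column degrees $d'_j$. The vectors $(\sqrt{d_i})$ and $(\sqrt{d'_j})$ both have squared norm $|S|$, so

$$\sum_{(i,j)\in S}\sqrt{d_id'_j}\le|S|\,\|P_t\|_{\rm op}.$$

Hence the $\lceil|S|/2\rceil$ entries with the smallest $d_id_j'$ form a valid block. Remove them and repeat. ∎

Let $M=\begin{pmatrix}0&A^\top\\-A&0\end{pmatrix}$, and split it accordingly into skew-symmetric matrices $M^1,\ldots,M^B$. From now on, indices range over $[n+m]$. Let $d_i^b$ be the number of nonzeros in row $i$ of $M^b$, and set

$$\Gamma=\max_{b,i,j}|M^b_{ji}|\,d_i^b\sqrt{d_j^b}.$$

Lemma 6 gives $1\le\Gamma\le4\Gamma(A)$. The parameters are

$$\mu=\frac\epsilon{\log(mn)},\qquad\bar\Phi=(B+1)\log(mn),\qquad W=6+200(\bar\Phi+1),$$

$$h=\frac1{10\Gamma BW},\qquad T=\Big\lceil\frac{8B}{h\mu}\log\frac{200\bar\Phi}{\epsilon^2}\Big\rceil,\qquad\delta=\frac{\epsilon^2}{600T}.$$

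The iterate $z$ and its approximation $\tilde z$ are held by a DriftMaintainer. Each block has a reference point $w^b\in\mathbb R_{>0}^{n+m}$, which need not be normalized. We maintain $G=\sum_bM^bw^b$.

**Algorithm 2.** Start with $\vartheta=0$ and $w^b=z$ for all $b$. In each of $T$ steps, call $\mathtt{Drift}$ and then perform at most one of the following operations.

- *Push* $(b,i,j)$, for $M^b_{ji}\ne0$, has probability $h\lambda^b_{ij}$, where
$$\lambda_{ij}^b=\Gamma\Big(\frac{\tilde z_j}{d_j^b}+\frac{\tilde z_i+w_i^b}{d_i^b}\Big).$$
It subtracts $\beta=M_{ji}^b(\tilde z_i-w_i^b)/\lambda_{ij}^b$ from $\vartheta_j$.
- *Exchange* $(b,i)$, for $d_i^b\ge1$, has probability $8h\Gamma(\tilde z_i+w_i^b)/d_i^b$. It subtracts $\beta=\frac{\tilde z_i-w_i^b}{2(\tilde z_i+w_i^b)}$ from $\vartheta_i$ and multiplies $w_i^b$ by $e^\beta$.
- *Copy* has probability $h\mu/(2B)$. It sets $w^b\gets z$ for all $b$.

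Abort if some $\|w^b\|_1+2$ exceeds $W$. Otherwise return the final $z$.

By the choice of $h$, the probabilities sum to at most $1$. In every push and exchange, $|\beta|\le1$.

#### 4.2.2 Convergence analysis

Let $u$ be the saddle point of $y^\top Ax+\mu\sum_jx_j\log x_j-\mu\sum_iy_i\log y_i$. Then $\mathrm{Gap}(u)\le\epsilon$, and $Mu+\mu\log u$ is constant on each simplex. Define

$$V_w(u)=\sum_i\Big(u_i\log\frac{u_i}{w_i}-u_i+w_i\Big),\qquad\Phi=V_z(u)+\sum_bV_{w^b}(u).$$

Initially $\Phi\le\bar\Phi$. The standard bound $V_w(u)\ge\|\sqrt w-\sqrt u\|_2^2$ implies

$$\|u-w\|_1^2\le2(2+\|w\|_1)V_w(u),\qquad\|w\|_1\le4+2V_w(u).\tag{10}$$

**Lemma 7.** *If $\Phi$ and $\Phi''$ are the potentials before and after a step, then, conditioned on the past,*

$$\Big(1+\frac{h\mu}{4B}\Big)\mathbb E\,\Phi''\le\Phi+3\delta.$$

*Proof.* Let $z$ and $\Phi'$ be the iterate and the potential just after $\mathtt{Drift}$. The three-point identity gives

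$$\Phi'\le\Phi-h\langle G+\mu\log z,\,z-u\rangle.\tag{11}$$

Subtracting $\beta$ from $\vartheta_j$ raises $V_z(u)$ by at most $\beta u_j+z_j(e^{-\beta}-1)\le\beta(u_j-z_j)+\beta^2z_j$. Put $D=\sum_{b,i}(\tilde z_i-w_i^b)^2/d_i^b$, summing over pairs with $d_i^b\ge1$. The definition of $\Gamma$ gives

$$\frac{z_j(M_{ji}^b)^2}{\lambda_{ij}^b}\le\frac{2(M^b_{ji})^2d_j^b}\Gamma\le\frac{2\Gamma}{(d_i^b)^2}.$$

So pushes contribute at most $h\langle M\tilde z-G,u-z\rangle+2h\Gamma D$ to the expected change in potential. Replacing $M\tilde z$ by $Mz$ here costs at most $\delta$.

In an exchange the terms $\pm\beta u_i$ cancel, and the potential changes by at most

$$z_i(e^{-\beta}-1)+w_i^b(e^\beta-1)\le-\frac{(\tilde z_i-w_i^b)^2}{4(\tilde z_i+w_i^b)}+\delta.$$

Exchanges therefore contribute at most $-2h\Gamma D+\delta$. Adding the effect of a copy,

$$\mathbb E\,\Phi''\le\Phi'+h\langle Mz-G,u-z\rangle+\frac{h\mu}2V_z(u)-\frac{h\mu}{2B}\sum_bV_{w^b}(u)+2\delta.\tag{12}$$

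Skew-symmetry and the optimality of $u$ give $\langle Mz+\mu\log z,z-u\rangle\ge\mu V_z(u)$. Together with (11) and (12), this yields

$$\mathbb E\,\Phi''\le\Phi-\frac{h\mu}{2B}\Phi'+2\delta.$$

Skew-symmetry and (10) also give

$$\langle Mz-G,u-z\rangle=\sum_b\langle M^b(u-w^b),u-z\rangle\le\sum_b\|u-w^b\|_1\|u-z\|_1\le BW\Phi'.$$

Hence (12) implies $\mathbb E\,\Phi''\le2\Phi'+2\delta$. Adding $h\mu/(4B)$ times this bound to the previous one proves the lemma. ∎

#### 4.2.3 Implementation details

We keep a sampling tree for each $w^b$. To draw a push or an exchange, we choose a block and an index distributed according to $\tilde z$ or $w^b$. For a push we then choose a uniformly random neighbor in the block. For an exchange we accept with probability $1/d_i^b$. This takes time $\widetilde O(1)$.

An exchange changes $d_i^b$ entries of $G$, so the expected number of such changes per step is at most $8h\Gamma BW\le1$. A copy costs $\widetilde O(\mathsf{nnz})$, and the expected number of copies is $\widetilde O(1)$.

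It remains to bound the movement of $\vartheta$. We have $h\|G\|_1\le h\Gamma BW\le1$, and each random operation moves $\vartheta$ by at most $1$. By induction, $\|\vartheta\|_1\le2/(h\mu)$ after every $\mathtt{Drift}$. That call therefore moved $\vartheta$ by $h\|G+\mu\vartheta\|_1\le3$. So DriftMaintainer takes expected time $\widetilde O(\mathsf{nnz}+T)$ in total.

#### 4.2.4 Algorithm guarantee

**Theorem 2.** *In the $\ell_1$-$\ell_1$ setting with $c=0$, a pair with $\mathrm{Gap}(x,y)\le\epsilon$ can be computed in expected time*

$$\widetilde O\big(\mathsf{nnz}+\Gamma(A)/\epsilon\big).$$

*Proof.* Let $\Phi_t$ be the potential after $t$ steps. By Lemma 7, the process $\Phi_t+3\delta(T-t)$, stopped on abort, is a nonnegative supermartingale. It starts at a value of at most $\bar\Phi+1$. By (10), an abort requires $\Phi_t>100(\bar\Phi+1)$, which has probability at most $0.01$ by the maximal inequality.

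Iterating Lemma 7 also gives

$$\mathbb E\big[\Phi_T\mathbf 1_{\text{no abort}}\big]\le\Big(1+\frac{h\mu}{4B}\Big)^{-T}\bar\Phi+3\delta T\le\frac{\epsilon^2}{100}.$$

So with probability at least $0.98$, the output has $V_z(u)\le\epsilon^2$ and hence $\|z-u\|_1\le3\epsilon$. The gap is $1$-Lipschitz in $\ell_1$, so the gap of $z$ in the original game is at most $6\epsilon$. Rescale $\epsilon$, and note that $T=\widetilde O(\Gamma(A)/\epsilon)$. ∎

## 5 Data structure implementation

### 5.1 RowSampler

Place the rows at the leaves of a binary tree of depth $D=\lceil\log_2m\rceil$. Draw independent vectors $\zeta_i\sim\mathcal N(0,I_k/k)$ with $k=\widetilde O(1)$. Each node $v$ stores $Z_v=\sum_{i\in v}\sqrt{\bar d_i}\,\zeta_ia_i^\top$. This gives the stated initialization and update times.

Let $q_v=\sum_{i\in v}q_i$ and $\tilde q_v=\|Z_vU\|_F^2$. Computing $\tilde q_v$ takes time $\widetilde O(n)$. For fixed $\bar d$ and $U$, with high probability every $\tilde q_v$ is within a factor $e^{1/(8D)}$ of $q_v$. Call such a query *accurate*.

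**Sampling.** Descend from the root through the nodes with $\tilde q_v>1/4$. For an accurate query, each level has at most $8\sum_i\min\{1,q_i\}$ such nodes. Leaves of this kind are sampled directly.

Every other row lies under a node $v$ at which the descent stopped, and $q_v\le1/2$. From each such node run a $\mathrm{Poisson}(2)$ number of independent walks, choosing each child with probability proportional to its estimate. A walk reaches row $i$ with probability $\pi_i\ge e^{-1/4}q_i/q_v\ge q_i$, and it computes $\pi_i$ along the way.

Rows are thus reached independently, with probabilities $1-e^{-2\pi_i}\ge q_i$. We keep a reached row with probability $q_i/(1-e^{-2\pi_i})$. The output has exactly the required distribution.

**Adaptivity.** Consider a run that uses an ideal sampler. Its queries are independent of the $\zeta_i$, so with probability $0.99$ all of them are accurate. On accurate queries the real and ideal output distributions coincide. The two runs can therefore be coupled to agree on this event.

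### 5.2 DriftMaintainer

Let $\kappa=1/(1+h\mu)$, and let $t$ count the calls to $\mathtt{Drift}$. As long as $\vartheta_j$ and $G_j$ are not changed directly after time $t_0$,

$$\vartheta_j(t)=-G_j/\mu+\big(\vartheta_j(t_0)+G_j/\mu\big)\kappa^{t-t_0}.$$

Expand the exponential around $\vartheta_j(t_0)$ to degree $O(\log(1/\delta))$. This gives a polynomial in $\kappa^t$ that approximates $e^{\vartheta_j(t)}$ to relative error $\delta/3$ while $|\vartheta_j(t)-\vartheta_j(t_0)|\le1$.

The first time at which this condition fails has a closed form, and we keep these times in a priority queue. We expand a coordinate again when its time arrives, or when $\vartheta_j$ or $G_j$ is changed. Each expansion of the first kind is charged to a unit of movement.

For each simplex, a binary tree stores the sum of the polynomials in every subtree. Evaluating these sums at $\kappa^t$ defines $\tilde z$ and supports queries and sampling. Each query, sample and expansion takes time $\widetilde O(1)$.

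## 6 Applications

### 6.1 Minimum enclosing ball

**Corollary 1.** *Given $m$ points in $\mathbb R^n$, an enclosing ball with radius within a factor $1+\epsilon$ of optimal can be found in expected time $\widetilde O(mn+n^{3/2}/\sqrt\epsilon)$.*

For $m\ge n$, this improves on $\widetilde O(mn+m\sqrt{n/\epsilon})$ [ALY16, CJST20] and on $\widetilde O(mn+n/\epsilon+mn^{2/3}\epsilon^{-1/3})$ [CJJS24].

*Proof.* Shift and scale the points so that $a_1=0$ and $\max_i\|a_i\|_2=1$. The function $\psi(x)=\max_i\frac12\|x-a_i\|_2^2$ is $1$-strongly convex. Its minimizer $x^*$ has value $\psi^*\in[1/8,1/2]$.

Suppose $\psi(x)\le\psi^*+\beta$ with $\beta\le1/2$. Put $\rho=\sqrt{2\beta}/4$, so that $\|x-x^*\|_2\le4\rho$. Over $v\in\mathbb B^n$, minimize

$$\psi(x+\rho v)-\tfrac{\rho^2}2\|v\|_2^2=\max_i\big\{\rho\langle x-a_i,v\rangle+\tfrac12\|x-a_i\|_2^2\big\}$$

to accuracy $\beta/16$. After division by $2\rho$, this is an $\ell_2$-$\ell_1$ game with accuracy $\Theta(\sqrt\beta)$. To ensure $\|c\|_\infty\le1$, delete the rows with $c_i<\max_jc_j-2$, which never attain the maximum, and shift $c$.

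The choice $\rho v=(x^*-x)/4$ has value at most $\psi^*+3\beta/4$. The new point therefore has error at most $3\beta/4+\beta/16+\rho^2/2=7\beta/8$. Starting from $x=0$, we need $O(\log(2/\epsilon))$ rounds. ∎

### 6.2 Linear systems

Let $Q\in\mathbb R^{n\times n}$ have singular values in $[1/\kappa,1]$, and suppose $\|Q^{-1}b\|_2\le1$. The problem $\min_{x\in\mathbb B^n}\|Qx-b\|_\infty$ is an $\ell_2$-$\ell_1$ game with $2n$ rows. Solving it to accuracy $1/(2\kappa\sqrt n)$ gives $\|x-Q^{-1}b\|_2\le1/2$, and repeating on the residual gives high accuracy.

Theorem 1 thus recovers the $\widetilde O(n^2\kappa)$ runtime of conjugate gradient on the normal equations. A bound of $\widetilde O(mn+n^{3/2-a}/\epsilon)$ with $a>0$ would solve every dense system with $\kappa\le n^a$ in nearly linear time. We know of no such algorithm.
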